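\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{enumerate}
\usepackage{fullpage}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\bbA}{\mathbb{A}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbT}{\mathbb{T}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\Qpbar}{\overline{\mathbb{Q}}_p}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\Ht}{\widetilde{H}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\SL}{\operatorname{SL}}
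\newcommand{\End}{\operatorname{End}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\WD}{\mathrm{WD}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\sph}{\mathrm{sph}}

\begin{document}
\title{Temperedness for big Hecke algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a reductive group over a number field with a compact maximal torus at infinity. We determine how the Hecke algebras away from $p$ act on the generic fibre of the completed homology of $G$. Only the families of representations in the Plancherel formula occur. Each occurs through its generic member, with a rank given by its Plancherel mass. This is an analogue of purity for families, together with a converse, that needs neither Galois representations nor a tempered classical point. We deduce that the big Hecke algebra has finitely many irreducible components, that each carries a positive proportion of the classical forms, and that the Hecke operators are algebraically independent on each. For definite unitary groups, Frobenius acts semisimply at the split places on a dense open subset of every component.
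\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation}
The local components of an irreducible geometric Galois representation are expected to be pure and Frobenius-semisimple. Saha \cite{Saha} showed what purity forces in a $p$-adic family. Write the Frobenius-semisimplified generic Weil--Deligne representation at a place away from $p$ as
\begin{equation}\label{Eqn: Saha}
\bigoplus_{i}\Sp_{t_i}(\chi_i\otimes\rho_i),
\end{equation}
with $\chi_i$ unramified and $\rho_i$ of finite image. Then every pure specialization is obtained by specializing the $\chi_i$, while the discrete data $(t_i,\rho_i)$ stay fixed. In particular the local automorphic type is constant among the pure points of an irreducible component. Related results are in \cite[\S 7.8]{BC} and \cite{JNS}.

Two questions remain. The first concerns general reductive groups. To apply Saha's theorem one needs Galois representations and a point known to be pure, and for most groups neither is available. For such groups the big Hecke algebra is only conjectured to be Noetherian \cite[\S 3]{EmertonICM}, so even the finiteness of its set of components requires proof. The second question is the converse. Are the $\chi_i$ free, or can there be relations among them, at one place or between several places? This matters for Frobenius semisimplicity, which can fail only where two constituents coincide.

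We answer both questions for the big Hecke algebras that act on completed homology in the middle degree.

\subsection{Temperedness for families}
Under the local Langlands correspondence, purity corresponds to temperedness up to a twist. The representations \eqref{Eqn: Saha} with fixed $(t_i,\rho_i)$ correspond to the inductions
$$I_\fo(\chi)=\operatorname{Ind}(\sigma\otimes\chi),$$
where $\sigma$ is a fixed discrete series representation of a Levi subgroup and $\chi$ runs over the complex torus $X_\fo$ of all its unramified characters. This description makes sense for any reductive group. We call such a collection $\fo$ a \emph{tempered family}. Its members with $\chi$ unitary form one term of the Plancherel formula.

The expected statement is therefore that a $p$-adic family of automorphic forms lies in finitely many tempered families. The converse is that it is Zariski dense in each of them.

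\subsection{Statement of temperedness for big Hecke algebras}\label{SubSec: set up}
Let $G$ be a nontrivial connected reductive group over a number field $F$ such that $G(F\otimes\bbR)$ has a compact maximal torus. This includes all unitary groups, all semisimple groups with discrete series, and all groups compact at infinity. Let $X$ be the symmetric space of $G(F\otimes\bbR)$ and let $2q$ be its dimension.

Let $p$ be any prime and let $\fp$ be a nonempty set of places of $F$ above $p$. Embed $G_\fp=\prod_{v\in\fp}G(F_v)$ in some $\GL_N(\bbQ_p)$ and put $K_r=G_\fp\cap(1+p^rM_N(\bbZ_p))$. Fix $r_0$ such that $K=K_{r_0}$ is a uniform pro-$p$ group, and fix a tame level $U=\prod_{v\notin\fp}U_v$. For $r\geq r_0$ put
$$Y_r=G(F)\backslash X\times G(\bbA_F^\infty)/UK_r,\qquad \Ht_j=\varprojlim_r H_j(Y_r,\bbZ_p).$$
Let $e$ be the absolute value of the Euler characteristic of $Y=Y_{r_0}$. It is a positive integer.

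The $\Ht_j$ are finitely generated over $\Lambda=\bbZ_p[[K]]$. Let $M$ be the quotient of $\Ht_q$ by its $\Lambda$-torsion. Let $D$ be the skew field of fractions of $\Lambda\otimes\Qpbar$. The \emph{generic fibre} of completed homology is
$$V=D\otimes_\Lambda M.$$
Fix a finite set of places containing those above $p$ and those where $U_v$ is not hyperspecial. Let $\calH^\sph$ be the spherical Hecke algebra over $\bbZ_p$ outside this set. The \emph{big Hecke algebra} $\bbT$ is the closure of its image in $\End_\Lambda(M)$. If $G$ is compact at infinity, then $M=\Ht_0$ and $\bbT$ is the usual inverse limit of the Hecke algebras of finite level.

Identify $\Qpbar$ with $\bbC$. Let $S$ be any finite set of finite places disjoint from $\fp$, and let $\calH$ be the complex Hecke algebra of $G_S=\prod_{v\in S}G(F_v)$ with respect to $U_S$. We consider the tempered families $\fo$ of $G_S$ for which $d_\fo=\dim I_\fo(\chi)^{U_S}$ is nonzero. There are finitely many. Let $m_\fo>0$ be the Plancherel mass of $\fo$, and let $P_\fo\subset\calH$ be the ideal of the elements that annihilate $I_\fo(\chi)$ for all $\chi$.

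\begin{theorem}[Temperedness for big Hecke algebras]\label{Thm: main}
The following hold.
\begin{enumerate}
\item There is a decomposition $V=\bigoplus_\fo V(\fo)$, stable under $D$, $\calH$ and $\bbT$, with
$$\dim_D V(\fo)=e\,m_\fo d_\fo .$$
Every nonzero $\calH$-submodule of $V(\fo)$ has annihilator exactly $P_\fo$. Every central element of $\calH$ outside $P_\fo$ acts bijectively on $V(\fo)$.
\item The ring $\bbT$ is reduced and has at most $e$ minimal primes. For each minimal prime $\fa$, the $\Lambda$-module $M/\fa M$ has positive rank.
\item The algebra $\calH^\sph\otimes\Qpbar$ injects into the function field of every irreducible component of $\Spec(\bbT\otimes\Qpbar)$.
\end{enumerate}
\end{theorem}

Since $P_\fo$ annihilates $V(\fo)$, the discrete data are constant on $V(\fo)$. Since nothing more annihilates it, the continuous parameters at the places of $S$ satisfy no relation. Part (3) says that on no component is there an algebraic relation among the Satake parameters at any finite number of places. We do not claim that a single $\fo$ occurs on each component, and the existence of $L$-packets suggests otherwise.

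The theorem has a counterpart for classical forms. Let $W$ be an irreducible algebraic representation over $\Qpbar$ of $G_\fp$, regarded as a group over $\bbQ_p$. Let $H^!_r(W)$ be the image of $H_q(Y_r,W)$ in Borel--Moore homology. It is a direct sum of spaces $(\pi^\infty)^{UK_r}$ attached to discrete automorphic representations $\pi$. The \emph{proportion} of a set of such $\pi$ is the dimension of their contribution divided by $\dim H_r^!(W)$.

\begin{theorem}\label{Thm: classical}
Fix $W$ and let $r\to\infty$.
\begin{enumerate}
\item For each $\fo$ choose a nonempty Zariski open subset $X_\fo^\circ\subset X_\fo$. For all $\pi$ outside a set of proportion $O(p^{-r})$, we have $\pi_S\simeq I_\fo(\chi)$ for some $\fo$ and some $\chi\in X_\fo^\circ$. If the $X_\fo^\circ$ are small enough, the family $\fo$ accounts for a proportion $m_\fo d_\fo+O(p^{-r})$.
\item Let $\fa$ be a minimal prime of $\bbT$. The $\pi$ whose Hecke eigenvalues define a continuous homomorphism $\bbT/\fa\to\Qpbar$ have proportion
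$$e^{-1}\rk_\Lambda(M/\fa M)+O(p^{-r}).$$
As $r$ varies, these points are Zariski dense in $\Spec\bbT/\fa$.
\end{enumerate}
\end{theorem}

\subsection{Applications}

\subsubsection{Frobenius semisimplicity}
Let $G$ be a definite unitary group of any rank as in \S\ref{SubSec: unitary}, and fix a split place away from $p$. Theorem \ref{Thm: unitary} shows that the Weil--Deligne representation at this place is Frobenius-semisimple on a dense open subset of every component of $\Spec\bbT$. On this subset the Frobenius-semisimplification in Saha's theorem can be omitted. The classical points where semisimplicity could fail have proportion $O(p^{-r})$. No hypothesis is made on the residual representations.

\subsubsection{Hilbert modular forms}
Fix a level and an algebraic relation among finitely many Hecke eigenvalues. Theorem \ref{Thm: Hilbert} shows that the number of Hilbert eigenforms of weight $(k,2,\dots,2)$ and trivial central character satisfying the relation is bounded independently of $k$. One such relation is that a given Hecke polynomial has a double root.

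\subsubsection{Related results}
With $o(1)$ in place of $O(p^{-r})$, theorem \ref{Thm: classical}(1) is a form of the Plancherel density theorem of Sauvageot \cite{Sauvageot} and Shin \cite{Shin}. The idea of turning a limit formula into a power saving by means of a theorem of Harris \cite{Harris} is due to Calegari and Emerton \cite{CE}. Bergeron, Linnell, L\"uck and Sauer \cite{BLLS} combined that theorem with L\"uck's approximation theorem \cite{Luck} to compare Iwasawa ranks with $L^2$-Betti numbers. We make the same comparison for all matrices over $\calH$. The new point is that these ranks determine the structure of $V$ and the components of $\bbT$.

Emerton and Pa\v{s}k\=unas \cite{EP} prove Zariski density theorems for classical points in big Hecke algebras. Hida \cite{Hida} studies the transcendence of Hecke operators in ordinary families for $\GL_2$. For elliptic modular forms, Coleman and Edixhoven \cite{ColemanEdixhoven} exclude double roots in weight two, and Calegari and Talebizadeh Sardari \cite{CS} prove a finiteness theorem for the relation $a_\ell=0$.

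\subsubsection{Limitations}
Our results are generic. They do not prove temperedness, the weight-monodromy conjecture or Frobenius semisimplicity at a prescribed classical point. They do not show that $\bbT$ is Noetherian. They also say nothing about a Hida family, or any other family, that lies in a proper closed subset of a component.

\subsection{Organization}
Section \ref{Sec: local} studies the ideals $P_\fo$. Section \ref{Sec: completed} compares ranks on $V$ with ranks at finite level. In \S\ref{Sec: ranks} we compute these ranks by the Plancherel formula. Theorems \ref{Thm: main} and \ref{Thm: classical} are proved in \S\ref{Sec: main}, and the applications are given in \S\ref{Sec: applications}.

\subsection{Notations}
The Haar measure on $G_S$ gives $U_S$ volume one. The subalgebra of $\Qbar$-valued functions in $\calH$ is $\calH_0$. The centres of $\calH$ and $\calH_0$ are $Z$ and $Z_0$. For an ideal $J$ and a module $N$, we write $N[J]$ for the submodule killed by $J$. An $m\times n$ matrix $a$ of operators on $N$ defines a map $N^n\to N^m$, whose rank is $\rk(a\,|\,N)$. A sequence of vector spaces indexed by $r$ is \emph{negligible} if its dimension is $O(p^{-r}[K:K_r])$. Implied constants may depend on everything except $r$ and, in \S\ref{SubSec: Hilbert}, the weight.

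\section{Tempered families of local representations}\label{Sec: local}

By \cite{Bernstein}, $Z$ is a finitely generated algebra and $\calH$ is a finite $Z$-module. The same then holds for $Z_0$ and $\calH_0$. In particular $\calH_0$ is Noetherian.

Two pairs consisting of a Levi subgroup and a discrete series representation define the same tempered family if they are conjugate up to an unramified twist. In each family we choose a unitary $\sigma$ with central character of finite order, and a parabolic subgroup from which to induce. Induction is normalized. We use the following facts.

\begin{enumerate}[(A)]
\item The modules $I_\fo(\chi)^{U_S}$ are the specializations of an action of $\calH$ on $\bbC[X_\fo]^{d_\fo}$. The representation $I_\fo(\chi)$ is irreducible for $\chi$ in a nonempty Zariski open subset (\cite[Th\'eor\`eme 3.2]{Sauvageot}, \cite[IV.2.2]{Waldspurger}). The centre $Z$ acts through a finite morphism $X_\fo\to\Spec Z$ \cite{Bernstein}. We denote its image by $\Theta_\fo$.
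\item Up to unramified twists, a reductive $p$-adic group has only finitely many discrete series representations with vectors fixed by a given compact open subgroup \cite[VIII.1.2]{Waldspurger}.
\item If $I_\fo(\chi)$ and $I_{\fo'}(\chi')$ have a common constituent and $\chi,\chi'$ are unitary, then $\fo=\fo'$ \cite[III.4.1]{Waldspurger}.
\item There are nonzero finite positive measures $\mu_\fo$ on the compact tori of unitary characters in $X_\fo$, absolutely continuous with respect to Haar measure, such that
\begin{equation}\label{Eqn: Plancherel}
h(1)=\sum_\fo\int\tr\big(h\,|\,I_\fo(\chi)\big)\,d\mu_\fo(\chi)\qquad(h\in\calH)
\end{equation}
\cite[VIII.1.1]{Waldspurger}. The number $m_\fo$ is the total mass of $\mu_\fo$. Thus $\sum_\fo m_\fo d_\fo=1$.
\end{enumerate}

The \emph{generic member} of $\fo$ is $V_\fo=\bbC(X_\fo)^{d_\fo}$. By (A), it is an absolutely simple module over $\calH\otimes\bbC(X_\fo)$. Its annihilator in $\calH$ is $P_\fo$. So for a two-sided ideal $J$ of $\calH$ or of $\calH_0$,
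\begin{equation}\label{Eqn: dichotomy}
\text{either } J\subset P_\fo,\qquad\text{or }\ JV_\fo=V_\fo\ \text{ and }\ V_\fo[J]=0.
\end{equation}

\begin{lemma}\label{Lemma: local}
The ideals $P_\fo$ have the following properties.
\begin{enumerate}
\item $P_\fo$ is spanned by $P_\fo\cap\calH_0$.
\item A two-sided ideal of $\calH$ strictly containing $P_\fo$ contains an element of $Z\smallsetminus P_\fo$. The analogous statement holds for $\calH_0$ and $P_\fo\cap\calH_0$.
\item A simple $\calH$-module killed by $P_\fo$ is a subquotient of $I_\fo(\chi)^{U_S}$ for some $\chi$.
\item If $P_\fo=P_{\fo'}$, then $\fo=\fo'$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) This is a weak form of the Galois stability of discrete series, which goes back to Clozel. We include an argument. Suppose that the trace $t$ on $\sigma$ of some $\Qbar$-valued test function is transcendental. By Casselman's criterion, the square-integrability of $\sigma$ is expressed by finitely many strict inequalities $|c_j|<1$, where the $c_j$ are values of exponents of Jacquet modules of $\sigma$.

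Let $T$ be the Zariski closure over $\Qbar$ of the point $(t,c_1,c_2,\dots)$. The generic points of $T$ are dense in $T(\bbC)$ for the usual topology, and $t$ is nonconstant on $T$. So there are infinitely many $\tau\in\Aut(\bbC/\Qbar)$ with distinct values $\tau(t)$ and with $|\tau(c_j)|<1$ for all $j$. The conjugates $\tau\sigma$ are pairwise distinct discrete series with the same central character and the same level. This contradicts (B).

Hence $\tau\sigma\simeq\sigma$ for all $\tau\in\Aut(\bbC/\Qbar)$. This group therefore permutes the members of $\fo$ and preserves $P_\fo$, which gives (1).

(2) By \eqref{Eqn: dichotomy}, the ideal $P_\fo$ is prime. The ring $\calH/P_\fo$ is finite and torsion-free over the domain $Z/(Z\cap P_\fo)$. After passing to the fraction field we get a finite-dimensional prime algebra, which is simple. So a nonzero ideal of $\calH/P_\fo$ contains a nonzero element of $Z/(Z\cap P_\fo)$. The proof for $\calH_0$ is the same.

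(3) Put $R=\bbC[X_\fo]$. The module $R^{d_\fo}$ is finite over $Z$ and faithful over $\calH/P_\fo$. Acting on a finite set of $Z$-generators embeds the left module $\calH/P_\fo$ in $N=(R^{d_\fo})^n$. Our simple module is a quotient of $\calH/P_\fo$ killed by a maximal ideal $\fm$ of $Z$. By the Artin--Rees lemma it is a subquotient of $N/\fm^kN$ for some $k$. The latter has a finite filtration whose graded pieces are of the form $I_\fo(\chi)^{U_S}$.

(4) If $P_\fo=P_{\fo'}$, then $\Theta_\fo=\Theta_{\fo'}$. By (A), there is a dense open subset of this variety above which all members of both families are irreducible. Unitary characters are Zariski dense in $X_\fo$, so some unitary $\chi$ lies above this subset. By (3), $I_\fo(\chi)\simeq I_{\fo'}(\chi')$ for some $\chi'$. If $\chi'$ were not unitary, the irreducible representation $I_{\fo'}(\chi')$ would be a standard module with nonzero exponent. It would then be non-tempered by the Langlands classification. So $\chi'$ is unitary, and (C) applies.
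\end{proof}

\section{Completed homology}\label{Sec: completed}

\subsection{Iwasawa modules}
For a finite extension $L/\bbQ_p$, the ring $\Lambda\otimes L$ is a Noetherian domain. The skew field $D$ is the union of the skew fields of fractions of these rings. Each module and matrix below is defined over some $L$. We use the following theorem of Harris \cite{Harris}, in the form dual to \cite[Theorem 2.1, Lemma 2.2]{CE}.

\begin{theorem}\label{Thm: Harris}
Let $N$ be a finitely generated $\Lambda\otimes L$-module. Then
$$\dim_L H_0(K_r,N)=\big(\rk N+O(p^{-r})\big)[K:K_r],$$
and $H_i(K_r,N)$ is negligible for $i>0$.
\end{theorem}

There is a spectral sequence
\begin{equation}\label{Eqn: ss}
H_i(K_r,\Ht_j\otimes W)\Longrightarrow H_{i+j}(Y_r,W),
\end{equation}
equivariant for the Hecke operators outside $\fp$. It is dual to \cite[Theorem 2.1.5]{EmertonInterpolation}. There is a similar one for the tower of boundaries $\partial Y_r$ of the Borel--Serre compactifications \cite{BorelSerre}, since $\partial Y$ is a finite complex (see \cite[\S 3]{BLLS}). By theorem \ref{Thm: Harris}, the edge map
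\begin{equation}\label{Eqn: edge}
(\Ht_j\otimes W)_{K_r}\longrightarrow H_j(Y_r,W)
\end{equation}
has negligible kernel and cokernel, and likewise for the boundary.

\begin{lemma}\label{Lemma: Betti}
The module $\Ht_q$ has rank $e>0$. The spaces $H_j(Y_r,W)$ for $j\neq q$, and $H_j(\partial Y_r,W)$ for all $j$, are negligible.
\end{lemma}

\begin{proof}
We follow \cite{CE}. The components of $Y$ are of the form $\Gamma\backslash X$. Each $\Gamma$ embeds in $K$, so it is torsion-free and the $K_r$ cut out a normal chain in $\Gamma$ with trivial intersection. By \cite{Luck}, the normalized Betti numbers along this chain tend to the $L^2$-Betti numbers of $\Gamma$. Since there is a compact maximal torus, these vanish outside degree $q$ and are positive in degree $q$ \cite{Borel,CheegerGromov1}. By \eqref{Eqn: edge} and theorem \ref{Thm: Harris}, $\Ht_j$ has rank $0$ for $j\neq q$ and rank $e$ for $j=q$.

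The boundary is glued from finitely many aspherical faces. The fundamental group of each face has an infinite normal nilpotent subgroup, so its $L^2$-Betti numbers vanish \cite{CheegerGromov2}. By \cite{Luck} and the Mayer--Vietoris spectral sequence, the Betti numbers of $\partial Y_r$ are $o([K:K_r])$. So the completed homology of the boundary has rank zero. The assertions for $W$ now follow from the spectral sequences and theorem \ref{Thm: Harris}.
\end{proof}

\subsection{Interior homology}
The space $H^!_r(W)$ is dual to the image of compactly supported cohomology in ordinary cohomology. The map between these two factors through the square-integrable harmonic forms. Thus $H^!_r(W)$ is a unitary module for the Hecke algebra outside $\fp$. In particular it is semisimple. It is also defined over $\Qbar$, so the eigenvalues of the elements of $Z_0$ on it are algebraic.

\begin{proposition}\label{Prop: comparison}
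There is a Hecke-equivariant quotient $B_r(W)$ of $(M\otimes W)_{K_r}$ which is isomorphic to a direct summand of $H^!_r(W)$ with negligible complement. The ring $\bbT$ acts on each simple summand of $B_r(W)$ by a continuous character. For every matrix $a$ over $\bbT\otimes_{\bbZ_p}\calH$,
\begin{equation}\label{Eqn: comparison}
\frac{\rk(a\,|\,B_r(W))}{\dim H^!_r(W)}=\frac{\rk(a\,|\,V)}{e}+O(p^{-r}).
\end{equation}
\end{proposition}

\begin{proof}
The space $(\Ht_q\otimes W)_{K_r}$ maps onto $(M\otimes W)_{K_r}$ with negligible kernel, by theorem \ref{Thm: Harris}. It maps to $H_r^!(W)$ with negligible kernel and cokernel, by \eqref{Eqn: edge} and lemma \ref{Lemma: Betti}. Let $B_r(W)$ be its quotient by the sum of the two kernels. This is a quotient of $(M\otimes W)_{K_r}$. It is also a subquotient, hence a summand, of $H^!_r(W)$.

On the finite-dimensional space $(M\otimes W)_{K_r}$, the rings $\bbT$ and $\calH^\sph$ span the same algebra. This gives the assertion on $\bbT$. For \eqref{Eqn: comparison}, apply theorem \ref{Thm: Harris} to the tensor product with $W$ of the cokernel of $a$ on $M$, and use that coinvariants commute with cokernels.
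\end{proof}

We write $B_r$ and $H^!_r$ when $W$ is trivial, and put $b_r=\dim H^!_r$.

\section{Ranks of Hecke operators}\label{Sec: ranks}

\begin{lemma}\label{Lemma: trace}
For $h\in\calH$ we have $b_r^{-1}\tr(h\,|\,H^!_r)\to h(1)$.
\end{lemma}

\begin{proof}
This is clear for the unit of $\calH$. So let $h$ be the characteristic function of $U_SgU_S$ with $g\notin U_S$. Choose $g_1,\dots,g_c\in G(\bbA_F^\infty)$ representing the components of $Y$, and put $\Gamma_i=G(F)\cap g_iUKg_i^{-1}$. Then
$$H_*(Y_r,\bbC)=\bigoplus_iH_*(\Gamma_i,\bbC[K/K_r]).$$
The operator $h$ is a sum of operators attached to double cosets $\Gamma_j\gamma\Gamma_i$. Here $\gamma\in G(F)$, the element $g_j^{-1}\gamma g_i$ has $S$-component in $U_Sg^{\pm1}U_S$, and it acts on $\bbC[K/K_r]$ through its $\fp$-component, which lies in $K$.

By \cite{BorelSerre}, $\bbZ$ has a finite resolution $C_i$ by finite free $\bbZ[\Gamma_i]$-modules. Put $\Gamma'=\Gamma_i\cap\gamma^{-1}\Gamma_j\gamma$. Choose a map of resolutions $f:C_i\to C_j$ compatible with the homomorphism $\Gamma'\to\Gamma_j$ given by conjugation by $\gamma$. The double coset acts on chains by
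$$x\otimes y\longmapsto\sum_{\delta\in\Gamma'\backslash\Gamma_i}f(\delta x)\otimes\gamma\delta y.$$
In bases of $C_i$ and $C_j$, this is a matrix whose entries are integral combinations of elements of $\Gamma_j\gamma\Gamma_i$. The matrix does not depend on $r$. Group elements act by permutation matrices, so the eigenvalues of $h$ on $H_*(Y_r,\bbC)$ are bounded independently of $r$.

Each element $\gamma'$ occurring in a diagonal entry is different from $1$, because its $S$-component is conjugate into $U_Sg^{\pm1}U_S$. Since $G(F)$ embeds in $G_\fp$, its image in $K$ is nontrivial. So it has trace zero on $\bbC[K/K_r]$ for large $r$. Hence the alternating sum of the traces of $h$ on $H_*(Y_r,\bbC)$ vanishes for large $r$. By lemma \ref{Lemma: Betti}, everything other than the quotient $H^!_r$ is negligible. As the eigenvalues are bounded, $\tr(h\,|\,H^!_r)=o(b_r)$.
\end{proof}

The next proof uses L\"uck's determinant argument \cite{Luck}, in the version for algebraic coefficients of \cite{DLMSY}.

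\begin{proposition}\label{Prop: rank}
For every matrix $a$ over $\calH_0$,
\begin{equation}\label{Eqn: rank}
\rk(a\,|\,V)=e\sum_\fo m_\fo\rk(a\,|\,V_\fo).
\end{equation}
The rank is taken over $D$ on the left and over $\bbC(X_\fo)$ on the right.
\end{proposition}

\begin{proof}
Let $n$ be the number of columns of $a$. After scaling, the entries of $a$ take values in the integers of a Galois number field $k$. Put $T=a^*a$, where $*$ combines transposition with $h^*(g)=\overline{h(g^{-1})}$. On a unitary module, $T$ is positive semidefinite and has the same kernel as $a$. Choose $C>1$ bounding the norms of $T$ and of its Galois conjugates on all unitary modules.

Let $\nu_r$ be $b_r^{-1}$ times the counting measure of the eigenvalues of $T$ on $(H^!_r)^n$. Let $\nu$ be the sum over $\fo$ of the $\mu_\fo$-integrals of the counting measures of the eigenvalues of $T$ on $(I_\fo(\chi)^{U_S})^n$. These measures have mass $n$ and are supported in $[0,C]$. By lemma \ref{Lemma: trace} and \eqref{Eqn: Plancherel}, the moments of $\nu_r$ tend to those of $\nu$. So $\nu_r\to\nu$ weakly.

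The image of $H_q(Y_r,\bbZ)$ is a lattice in $H^!_r$ stable under the double cosets. So the product $\delta_r$ of the nonzero eigenvalues of $T$ is a nonzero integer of $k$. Each conjugate of $\delta_r$ is the corresponding product for a conjugate of $T$, and thus has absolute value at most $C^{nb_r}$. The norm of $\delta_r$ has absolute value at least $1$. Hence, for $0<\varepsilon<1$,
$$1\leq\varepsilon^{\,b_r\nu_r((0,\varepsilon))}\,C^{\,nb_r[k:\bbQ]},\qquad\text{so}\qquad
\nu_r((0,\varepsilon))\leq\frac{n[k:\bbQ]\log C}{|\log\varepsilon|}.$$
Weak convergence gives $\limsup\nu_r(\{0\})\leq\nu(\{0\})\leq\liminf\nu_r([0,\varepsilon))$. Letting $\varepsilon\to0$, we obtain $\nu_r(\{0\})\to\nu(\{0\})$.

The rank of $a$ on $I_\fo(\chi)^{U_S}$ equals $\rk(a\,|\,V_\fo)$ outside a proper Zariski closed subset of $X_\fo$, and such a subset has $\mu_\fo$-measure zero. So $b_r^{-1}\rk(a\,|\,H^!_r)$ tends to $\sum_\fo m_\fo\rk(a\,|\,V_\fo)$. By proposition \ref{Prop: comparison}, it also tends to $\rk(a\,|\,V)/e$.
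\end{proof}

\section{Temperedness for big Hecke algebras}\label{Sec: main}

\subsection{The generic fibre}
The varieties $\Theta_\fo$ can be nested. For example, the Steinberg point lies on the variety of the unramified principal series. So we must show that $V$ contains no extensions between different families. The next lemma does this.

\begin{lemma}\label{Lemma: splitting}
For every two-sided ideal $J$ of $\calH_0$,
$$V=V[J]\oplus JV\qquad\text{and}\qquad\dim_DV[J]=e\sum_{\fo:\,J\subset P_\fo}m_\fo d_\fo .$$
\end{lemma}

\begin{proof}
Choose a finite set generating $J$ both as a left ideal and as a right ideal. Arrange it in a row $u$ and in a column $u'$. On any module $N$, the image of $u$ is $JN$ and the kernel of $u'$ is $N[J]$. By \eqref{Eqn: dichotomy}, the three matrices $u$, $u'$ and $u'u$ have rank $0$ on $V_\fo$ if $J\subset P_\fo$, and rank $d_\fo$ otherwise. By \eqref{Eqn: rank}, all three have rank $e\sum_{J\not\subset P_\fo}m_\fo d_\fo$ on $V$.

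The equality of the ranks of $u$ and $u'u$ gives $JV\cap V[J]=0$. The equality of the ranks of $u$ and $u'$ shows that these two subspaces have complementary dimensions.
\end{proof}

\begin{proof}[Proof of theorem \ref{Thm: main}]
(1) Let $\epsilon_J$ be the projector onto $V[J]$ along $JV$. It is $\calH$-linear and commutes with every $\calH_0$-linear endomorphism of $V$. So the $\epsilon_J$ commute with $\bbT$ and with each other, and $\epsilon_J\epsilon_{J'}=\epsilon_{J+J'}$. Attach to $\epsilon_J$ the set $\{\fo:J\subset P_\fo\}$. By lemma \ref{Lemma: splitting} and inclusion--exclusion, the rank of any Boolean combination of the $\epsilon_J$ is the sum of $e\,m_\fo d_\fo$ over the corresponding set of families.

Write $\epsilon_\fo$ for the projector attached to $P_\fo\cap\calH_0$. Let $V(\fo)$ be the image of
$$\epsilon_\fo\prod_{\fo':\,P_{\fo'}\not\subset P_\fo}(1-\epsilon_{\fo'}).$$
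By lemma \ref{Lemma: local}(1) and (4), the corresponding set is $\{\fo\}$. So these projectors are orthogonal, their sum is $1$, and $\dim_DV(\fo)=e\,m_\fo d_\fo$. Moreover $P_\fo$ kills $V(\fo)$, and $V(\fo)[J]=0$ whenever $J\not\subset P_\fo$. In particular each element of $Z_0\smallsetminus P_\fo$ is injective on $V(\fo)$.

Now let $z\in Z\smallsetminus P_\fo$. Write $z=\sum c_iz_i$ with $z_i\in Z_0$ and with the $c_i\in\bbC$ linearly independent over $\Qbar$. We may assume that $z_1\notin P_\fo$. The $z_i$ are simultaneously diagonalizable on $B_r$ with algebraic eigenvalues. So $z$ and the column $(z_i)$ have the same kernel on $B_r$. By \eqref{Eqn: comparison} they have the same rank on $V$, and hence the same kernel. It follows that $z$ is injective on $V(\fo)$, and therefore bijective. The assertion on annihilators now follows from lemma \ref{Lemma: local}(2).

(2) Every $\tau\in\bbT$ is diagonalizable on $B_r$. By \eqref{Eqn: comparison}, $\tau$ and $\tau^2$ have the same rank on $V$. So $V=\ker\tau\oplus\tau V$.

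Write $V$ as a direct sum of as many nonzero $\bbT$-stable $D$-subspaces $V_1,\dots,V_s$ as possible. Then $s\leq e$. By maximality, each $\tau$ is either zero or bijective on each $V_i$. So the annihilator $\fa_i$ of $V_i$ is prime. Since $M$ embeds in $V$, we have $\bigcap\fa_i=0$. Thus $\bbT$ is reduced and every minimal prime is one of the $\fa_i$. Finally $V/\fa_iV$ surjects onto $V_i$, so $M/\fa_iM$ has positive rank.

(3) A nonzero element $z$ of $\calH^\sph\otimes\Qpbar$ lies in $\calH$ for some set $S$ of hyperspecial places. For this $S$, the only family is the unramified principal series \cite{Macdonald}, and its ideal is zero by the Satake isomorphism. By (1), $z$ is bijective on $V$.

The torsion-free module $M$ embeds in a free $\Lambda$-module, so $\bbT\otimes\Qpbar$ acts faithfully on $V$. Thus $z$ is not a zero divisor in this ring, and it lies in no minimal prime.
\end{proof}

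\subsection{Classical points}

\begin{proof}[Proof of theorem \ref{Thm: classical}]
By proposition \ref{Prop: comparison}, we may count in $B_r(W)$.

(1) Shrink $X_\fo^\circ$ so that it consists of irreducible members. For each $\fo$ we choose $z_\fo\in Z_0\smallsetminus P_\fo$ such that
\begin{enumerate}[(i)]
\item $z_\fo\in P_\fo+P_{\fo'}$ whenever $P_{\fo'}\not\subset P_\fo$;
\item $z_\fo$ vanishes at every $\Qbar$-point of $\Theta_\fo$ in the image of $X_\fo\smallsetminus X_\fo^\circ$.
\end{enumerate}
Each condition in (i) can be met by lemma \ref{Lemma: local}(1) and (2). The image in (ii) is a proper closed subset of $\Theta_\fo$, so some $z\in Z\smallsetminus P_\fo$ vanishes on it. If we write $z=\sum c_iz_i$ as above, then every $z_i$ vanishes at its $\Qbar$-points, and one $z_i$ lies outside $P_\fo$. We take for $z_\fo$ the product of the elements so obtained.

Let $\calP_\fo$ be the set of simple $\calH$-modules killed by $P_\fo$ but not by $z_\fo$. These sets are disjoint by (i) and lemma \ref{Lemma: local}(4). If $\pi$ contributes to $B_r(W)$ and $\pi_S^{U_S}\in\calP_\fo$, then $\pi_S\simeq I_\fo(\chi)$ with $\chi\in X_\fo^\circ$, by lemma \ref{Lemma: local}(3) and (ii).

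The part of the semisimple module $B=B_r(W)$ belonging to $\calP_\fo$ has dimension
$$\dim B/P_\fo B-\dim B/(P_\fo B+z_\fo B).$$
On the other hand, $V/P_\fo V$ is the sum of the $V(\fo')$ with $P_{\fo'}\supset P_\fo$. The element $z_\fo$ is bijective on $V(\fo)$, and by (i) it kills the other terms. So by \eqref{Eqn: comparison}, the proportion of $\calP_\fo$ is $m_\fo d_\fo+O(p^{-r})$. These proportions add up to $1+O(p^{-r})$, which proves the first assertion.

For the second, fix elements satisfying (i), and take each $X_\fo^\circ$ inside the locus where the corresponding element is nonzero and $I_\fo(\chi)$ is irreducible. The members indexed by the different $X^\circ_\fo$ are then distinct, and the count above applies to each family.

(2) Since $\Lambda$ is Noetherian, $\fa M=\tau_1M+\dots+\tau_nM$ for some $\tau_i\in\fa$. The representations in question make up $B_r(W)/\fa B_r(W)$. So the formula is \eqref{Eqn: comparison} for the row $(\tau_i)$.

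If $\tau\notin\fa$, then $\tau$ is bijective on a nonzero summand of $V$ killed by $\fa$. Hence $M/(\fa M+\tau M)$ has smaller rank than $M/\fa M$. So $\tau$ is nonzero at a positive proportion of these points, which proves the density.
\end{proof}

\section{Families of Galois representations}\label{Sec: applications}

\subsection{Definite unitary groups}\label{SubSec: unitary}
Let $E$ be a CM field with maximal totally real subfield $F\neq\bbQ$. Let $G$ be a unitary group in $n$ variables for $E/F$ which is compact at infinity and quasi-split at all finite places. Each automorphic representation $\pi$ of $G$ has a semisimple Galois representation $\rho_\pi:G_E\to\GL_n(\Qpbar)$. At a place $w\nmid p$ split over $F$, the semisimplification of $\rho_\pi$ on the Weil group $W_w$ corresponds to the supercuspidal support of $\pi_w$, up to the usual normalization \cite[Theorem 2.3]{Guerberoff}.

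The traces of the $\rho_\pi$ of trivial weight glue to a continuous pseudorepresentation $G_E\to\bbT$ \cite[Proposition 7.1.1]{Chenevier}. So every continuous homomorphism $x:\bbT\to\Qpbar$ has a semisimple Galois representation $\rho_x$.

\begin{theorem}\label{Thm: unitary}
Let $w\nmid p$ be a place of $E$ split over $F$. The tame level at $w$ is arbitrary.
\begin{enumerate}
\item For each $W$, the $\pi$ for which $\WD(\rho_\pi|_{W_w})$ is not Frobenius-semisimple have proportion $O(p^{-r})$.
\item For each minimal prime $\fa$ of $\bbT$ there is $\Delta\in\bbT\smallsetminus\fa$ such that $\WD(\rho_x|_{W_w})$ is Frobenius-semisimple whenever $x(\Delta)\neq0$.
\end{enumerate}
\end{theorem}

\begin{proof}
Call a representation of $W_w$ multiplicity free if its Jordan--H\"older factors are pairwise non-isomorphic. Such a representation has no nonzero endomorphism $f$ with $f^2=0$, since the image of $f$ would occur both in $\ker f$ and in the quotient by $\ker f$. So it has no nonzero nilpotent endomorphism.

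In a Weil--Deligne representation, the unipotent part of Frobenius commutes with the Weil group. The underlying representation of $W_w$ has the same Jordan--H\"older factors as the $p$-adic representation it comes from. Hence multiplicity free implies Frobenius-semisimple.

(1) A discrete series representation of a general linear group has a supercuspidal support without repetition. So for $\chi$ in a nonempty Zariski open subset of $X_\fo$, the same holds for $I_\fo(\chi)$. Now apply theorem \ref{Thm: classical}(1), with $S$ the place below $w$.

(2) By the proof of (1), theorem \ref{Thm: main}(2) and theorem \ref{Thm: classical}(2), there is a classical point $x_0$ of $\bbT/\fa$ of trivial weight with $\rho_{x_0}|_{W_w}$ multiplicity free. The group algebra $\Qpbar[W_w]$ then surjects onto the product of the endomorphism algebras of the Jordan--H\"older factors. So some element of it has $n$ distinct eigenvalues in $\rho_{x_0}$. This is a Zariski open condition on finitely many coefficients, so it is also satisfied by an element $y\in\bbZ[W_w]$.

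The characteristic polynomial of $y$ for the pseudorepresentation has coefficients in $\bbT[1/p]$. Let $\Delta\in\bbT$ be its discriminant multiplied by a suitable power of $p$. Then $x_0(\Delta)\neq0$, so $\Delta\notin\fa$. If $x(\Delta)\neq0$, then $\rho_x(y)$ has $n$ distinct eigenvalues, so $\rho_x|_{W_w}$ is multiplicity free.
\end{proof}

\subsection{Hilbert modular forms}\label{SubSec: Hilbert}
Theorem \ref{Thm: main} concerns the Iwasawa module itself, so it also gives information at fixed level as the weight grows. We use the following result of Fu \cite[Theorem 1.4]{Fu}, which builds on work of Ardakov and Wadsley.

\begin{theorem}\label{Thm: Fu}
Let $p$ be odd and let $K$ be a product of $s$ copies of the first congruence subgroup of $\SL_2(\bbZ_p)$. Let $N$ be a finitely generated $\bbZ_p[[K]][1/p]$-module. Put $W_k=\bigotimes_{i=1}^s\Sym^{k_i-2}$. Then
$$\dim H_j(K,N\otimes W_k)=O\big(k_1\cdots k_s/\min_ik_i\big)$$
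for $j>0$, and also for $j=0$ if $N$ has rank zero.
\end{theorem}

\begin{theorem}\label{Thm: Hilbert}
Let $F$ be a totally real field and let $1\leq s\leq[F:\bbQ]$. Let $\fn$ be a nonzero ideal, let $v_1,\dots,v_m$ be distinct finite places not dividing $\fn$, and let $f\in\bbC[x_1,\dots,x_m]$ be nonzero. Consider the cuspidal representations $\pi$ of $\PGL_2(\bbA_F)$ of conductor dividing $\fn$ and of even weight $(k_1,\dots,k_s,2,\dots,2)$. The number of those satisfying
$$f\big(T_{v_1}(\pi),\dots,T_{v_m}(\pi)\big)=0$$
is $O(k_1\cdots k_s/\min_ik_i)$, where $T_v(\pi)$ is the eigenvalue of the standard Hecke operator of $\PGL_2(F_v)$. In particular this number is bounded when $s=1$.
\end{theorem}

\begin{proof}
The $T_v(\pi)$ are algebraic. Expanding the coefficients of $f$ in a basis over $\Qbar$, and then taking a norm, we may assume that $f$ has integer coefficients. Put $z=f(T_{v_1},\dots,T_{v_m})$.

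Take $G=\PGL_2$ with level $\Gamma_0(\fn)$. Choose an odd prime $p$ split in $F$ and prime to $\fn v_1\cdots v_m$. Let $\fp$ consist of the $s$ places that correspond, through $\Qpbar\simeq\bbC$, to the varying weights. Let $K$ be the product of the first congruence subgroups at these places. As $p$ is odd, it is the group of theorem \ref{Thm: Fu}.

As in the proof of theorem \ref{Thm: main}(3), $z$ is bijective on $V$. So $\Ht_q/z\Ht_q$ has rank zero. Each $\pi$ to be counted contributes to the kernel of $z$ on $H_q(Y,W_k)$. This kernel has the same dimension as the cokernel. By \eqref{Eqn: ss}, that dimension is at most
$$\dim H_0\big(K,(\Ht_q/z\Ht_q)\otimes W_k\big)+\sum_{j>0}\dim H_j\big(K,\Ht_{q-j}\otimes W_k\big).$$
Theorem \ref{Thm: Fu} bounds each term.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BC} J.~Bella\"iche and G.~Chenevier, \emph{Families of Galois representations and Selmer groups}, Ast\'erisque \textbf{324} (2009).

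\bibitem{BLLS} N.~Bergeron, P.~Linnell, W.~L\"uck and R.~Sauer, \emph{On the growth of Betti numbers in $p$-adic analytic towers}, Groups Geom. Dyn. \textbf{8} (2014); arXiv:1204.3298.

\bibitem{Bernstein} J.~Bernstein, \emph{Le ``centre'' de Bernstein} (r\'edig\'e par P.~Deligne), in Repr\'esentations des groupes r\'eductifs sur un corps local, Hermann, 1984.

\bibitem{Borel} A.~Borel, \emph{The $L^2$-cohomology of negatively curved Riemannian symmetric spaces}, Ann. Acad. Sci. Fenn. Ser. A I Math. \textbf{10} (1985).

\bibitem{BorelSerre} A.~Borel and J.-P.~Serre, \emph{Corners and arithmetic groups}, Comment. Math. Helv. \textbf{48} (1973).

\bibitem{CE} F.~Calegari and M.~Emerton, \emph{Bounds for multiplicities of unitary representations of cohomological type in spaces of cusp forms}, Ann. of Math. \textbf{170} (2009); arXiv:0704.0662.

\bibitem{CS} F.~Calegari and N.~Talebizadeh Sardari, \emph{Vanishing Fourier coefficients of Hecke eigenforms}, Math. Ann. \textbf{381} (2021).

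\bibitem{CheegerGromov1} J.~Cheeger and M.~Gromov, \emph{Bounds on the von Neumann dimension of $L^2$-cohomology and the Gauss--Bonnet theorem for open manifolds}, J. Differential Geom. \textbf{21} (1985).

\bibitem{CheegerGromov2} J.~Cheeger and M.~Gromov, \emph{$L_2$-cohomology and group cohomology}, Topology \textbf{25} (1986).

\bibitem{Chenevier} G.~Chenevier, \emph{Familles $p$-adiques de formes automorphes pour $\GL_n$}, J. Reine Angew. Math. \textbf{570} (2004).

\bibitem{ColemanEdixhoven} R.~Coleman and B.~Edixhoven, \emph{On the semi-simplicity of the $U_p$-operator on modular forms}, Math. Ann. \textbf{310} (1998).

\bibitem{DLMSY} J.~Dodziuk, P.~Linnell, V.~Mathai, T.~Schick and S.~Yates, \emph{Approximating $L^2$-invariants and the Atiyah conjecture}, Comm. Pure Appl. Math. \textbf{56} (2003).

\bibitem{EmertonInterpolation} M.~Emerton, \emph{On the interpolation of systems of eigenvalues attached to automorphic Hecke eigenforms}, Invent. Math. \textbf{164} (2006).

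\bibitem{EmertonICM} M.~Emerton, \emph{Completed cohomology and the $p$-adic Langlands program}, Proceedings of the ICM, Seoul 2014, vol.~II.

\bibitem{EP} M.~Emerton and V.~Pa\v{s}k\=unas, \emph{On the density of supercuspidal points of fixed regular weight in local deformation rings and global Hecke algebras}, J. \'Ec. polytech. Math. \textbf{7} (2020); arXiv:1809.06598.

\bibitem{Fu} W.~Fu, \emph{Sharp bounds for multiplicities of Bianchi modular forms}, Ann. of Math. \textbf{200} (2024); arXiv:2201.11190.

\bibitem{Guerberoff} L.~Guerberoff, \emph{Modularity lifting theorems for Galois representations of unitary type}, Compos. Math. \textbf{147} (2011).

\bibitem{Harris} M.~Harris, \emph{$p$-adic representations arising from descent on abelian varieties}, Compositio Math. \textbf{39} (1979); correction, ibid. \textbf{121} (2000).

\bibitem{Hida} H.~Hida, \emph{Transcendence of Hecke operators in the big Hecke algebra}, Duke Math. J. \textbf{163} (2014).

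\bibitem{JNS} C.~Johansson, J.~Newton and C.~Sorensen, \emph{Local Langlands correspondence in rigid families}, Pacific J. Math. \textbf{309} (2020).

\bibitem{Luck} W.~L\"uck, \emph{Approximating $L^2$-invariants by their finite-dimensional analogues}, Geom. Funct. Anal. \textbf{4} (1994).

\bibitem{Macdonald} I.~G.~Macdonald, \emph{Spherical functions on a group of $p$-adic type}, Publ. Ramanujan Inst. \textbf{2}, Madras, 1971.

\bibitem{Saha} J.~P.~Saha, \emph{Purity for families of Galois representations}, Ann. Inst. Fourier \textbf{67} (2017).

\bibitem{Sauvageot} F.~Sauvageot, \emph{Principe de densit\'e pour les groupes r\'eductifs}, Compositio Math. \textbf{108} (1997).

\bibitem{Shin} S.~W.~Shin, \emph{Automorphic Plancherel density theorem}, Israel J. Math. \textbf{192} (2012).

\bibitem{Waldspurger} J.-L.~Waldspurger, \emph{La formule de Plancherel pour les groupes $p$-adiques (d'apr\`es Harish-Chandra)}, J. Inst. Math. Jussieu \textbf{2} (2003).

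\end{thebibliography}

\end{document}
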